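# Proper actions on reductive homogeneous spaces of arbitrary corank

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kassel proved that if a discrete group Γ acts properly on a reductive homogeneous space G/H of corank one, then almost all of its Cartan projection lies in one component of the complement of that of H, unless Γ is torsion or virtually cyclic. We remove the corank hypothesis over every local field: the Cartan projection of Γ is null-homotopic at infinity in this complement, unless Γ is torsion or virtually ℤⁿ. For cocompact actions of real groups, we prove that the separation from H is linear and uniform under small deformations. This proves the openness conjecture for compact quotients, which Kassel and Tholozan established in corank one. We also show that, when π₁(G/H) is finite, completeness of a closed (G,G/H)-manifold depends only on its homotopy type.

## 1. Introduction

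### 1.1. Previous results

Let $\mathbf k$ be a local field. Let $G$ be the group of $\mathbf k$-points of a connected semisimple $\mathbf k$-group, and $H$ that of a connected reductive $\mathbf k$-subgroup. Let $\mu:G\to V^+\subset V$ be a Cartan projection and $W$ the restricted Weyl group. After conjugation, a maximal split torus of $H$ determines a subspace $V_H\subset V$. Its codimension
$$m=\operatorname{rank}_{\mathbf k}G-\operatorname{rank}_{\mathbf k}H$$
is the *corank*. Put
$$C_H=V^+\cap W\cdot V_H,\qquad \Omega_H=V^+\setminus C_H .$$

Our starting point is the following theorem, in which $\iota$ is the opposition involution.

**Theorem** (Kassel [K1, Theorem 1.2]). *Suppose $m=1$. Let $\Gamma<G$ be a discrete non-torsion group acting properly on $G/H$. There is a component $C$ of $\Omega_H$ such that $\mu(\gamma)\in C\cup\iota(C)$ for all but finitely many $\gamma\in\Gamma$. If $\Gamma$ is not virtually cyclic, then $\iota(C)=C$.*

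For $m\ge2$ the set $\Omega_H$ is connected, and I know of no earlier analogue for general $\Gamma$. Benoist [B2] proved that the limit cone of a Zariski-dense group is convex. That result needs Zariski density and describes $\mu(\Gamma)$ at linear scale, whereas properness allows $\mu(\Gamma)$ to leave $C_H$ sublinearly.

Later work strengthened Kassel's theorem for *cocompact* actions of real groups. Kassel and Tholozan [KT] proved that, in any corank, the distance from $\mu(\gamma)$ to $\mu(H)$ then grows linearly in the word length. In corank one they used Anosov representations to deduce that acting properly and cocompactly is an open condition in $\operatorname{Hom}(\Gamma,G)$. They state openness for all reductive $H$ as a conjecture [KT, Conjecture 1.7]. Earlier cases concern standard quotients [Ko2, K2] and rank-one group manifolds [GK, GGKW].

Openness is related to the question whether closed manifolds locally modelled on $G/H$ are complete. They are for anti-de Sitter space, by Klingler [Kl]. For rank-one group manifolds, Tholozan [T] proved that completeness is a closed condition. With openness, this makes the complete structures a union of components of the deformation space.

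### 1.2. New results

Let $S\subset\Gamma$ be finite and symmetric, and let $\Gamma'\subset\Gamma$ be any subset. The *Rips complex* $P_S(\Gamma')$ has vertex set $\Gamma'$. A finite set of vertices spans a simplex if $\gamma'\gamma^{-1}\in S$ for any two distinct members $\gamma,\gamma'$. We extend $\mu$ affinely over the simplices.

**Theorem A.** *Let $\mathbf k$ be any local field and let $G/H$ have any corank. Let $\Gamma<G$ be a discrete non-torsion group acting properly on $G/H$. For every finite symmetric $S\subset\Gamma$ there is a finite $F\subset\Gamma$ such that $\mu$ restricts to a map*
$$\mu:P_S(\Gamma\setminus F)\longrightarrow\Omega_H$$
*with the following properties.*

1. *If $\Gamma$ is not virtually $\mathbb Z^n$ for any $n$, the map is null-homotopic.*
2. *If $\Gamma$ is virtually $\mathbb Z^n$, the map factors up to homotopy through the sphere $\mathbb S^{n-1}$.*

Neither finite generation nor Zariski density is assumed. Taking connected components when $m=1$ gives Kassel's theorem.

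In corank $m$, each $V\setminus wV_H$ is homotopy equivalent to $\mathbb S^{m-1}$. Theorem A therefore implies that **no $(m-1)$-cycle near infinity in $\Gamma$ links any $wV_H$, unless $\Gamma$ is virtually $\mathbb Z^m$**. This exception occurs for every $m\geq1$ (§2.4).

In the next two theorems, $G$ is a connected real linear reductive group, realized as a closed subgroup of $\mathrm{GL}_N(\mathbb R)$ stable under transposition, and $K=G\cap \mathrm O(N)$.

**Theorem B.** *Let $H$ be any closed subgroup of $G$. Let $\Gamma<G$ be a discrete group acting properly and cocompactly on $G/H$, with a word length $|\cdot|$. There are a neighbourhood $\mathcal U\subset\operatorname{Hom}(\Gamma,G)$ of the inclusion and constants $c,C>0$ such that every $\rho\in\mathcal U$ satisfies the following.*

1. *The homomorphism $\rho$ is faithful and discrete, and its action on $G/H$ is smoothly conjugate to the original action. In particular, it is proper and cocompact.*
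2. *For all $\gamma\in\Gamma$,*
$$d\big(\mu(\rho(\gamma)),\mu(H)\big)\ge c|\gamma|-C .$$

Part (1) proves [KT, Conjecture 1.7], even without assuming $H$ reductive. Part (2) makes the sharpness theorem of [KT] locally uniform in $\rho$. Our proof does not use that theorem.

**Theorem C.** *Let $H<G$ be closed with finitely many components, conjugated so that $K_H=K\cap H$ is a maximal compact subgroup of $H$. Put $d=\dim K/K_H$. Let a discrete group $\Gamma$ act smoothly, properly and cocompactly on a connected manifold $Y$. Let $\delta:Y\to G/H$ be a local diffeomorphism, equivariant for a homomorphism $\rho:\Gamma\to G$.*

*Then $Y$ is homotopy equivalent to a $d$-manifold, and*
$$\delta\text{ is a finite covering}\iff H_d(Y;\mathbb Z/2)\ne0 .$$

A $(G,G/H)$-structure is *complete* if its developing map is a covering. Applying Theorem C to the developing map gives the following.

**Corollary D.** *With $H$ as in Theorem C, suppose that $G$ acts faithfully on $G/H$ and that $\pi_1(G/H)$ is finite. A closed connected $(G,G/H)$-manifold $M$ is complete if and only if $H_d(\widetilde M;\mathbb Z/2)\neq0$. Hence, if $M$ is complete, so is every $(G,G/H)$-structure on every closed manifold homotopy equivalent to $M$.*

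This goes beyond the known results even in corank one. It applies with $d=3$ to $\mathrm{SO}(4,\mathbb C)/\mathrm{SO}(3,\mathbb C)\cong\mathrm{SL}_2(\mathbb C)$. There, Tholozan's union of components is either empty or the whole deformation space. It also shows that a closed pseudo-Riemannian manifold of signature $(p,q)$, with $q\ge2$ and curvature $-1$, is geodesically complete if and only if $H_q(\widetilde M;\mathbb Z/2)\ne0$. For this, pass to a finite cover and use $\mathrm{SO}_0(p,q+1)/\mathrm{SO}_0(p,q)$.

I do not prove that all closed manifolds modelled on reductive homogeneous spaces are complete, nor a non-Archimedean version of Theorem B.

## 2. Proof of Theorem A

Fix a $W$-invariant Euclidean norm on $V$ and an algebraic embedding $G\subset \mathrm{GL}_N(\mathbf k)$. We use four standard facts.

**(F1)** The map $\mu$ is proper, and for all $g,x,g'\in G$,
$$\|\mu(gxg')-\mu(x)\|\le\|\mu(g)\|+\|\mu(g')\| .$$
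See [K1, §2].

**(F2)** A discrete group $\Gamma$ acts properly on $G/H$ if and only if $d(\mu(\gamma),C_H)\to\infty$ as $\gamma$ leaves the finite subsets of $\Gamma$. This is the Benoist–Kobayashi criterion [B1, Ko1], since $\mu(H)$ and $C_H$ are at finite Hausdorff distance.

**(F3)** There are a basis $(\chi_i)$ of $V^*$ consisting of forms nonnegative on $V^+$, rational $\mathbf k$-representations $\tau_i$, and operator norms, such that
$$\log\|\tau_i(g)\|=\chi_i(\mu(g))\qquad(g\in G).$$
The $\chi_i$ are positive multiples of the fundamental weights. See [K2, §2.5].

**(F4)** Over any field, a finitely generated linear torsion group is finite. The Zariski identity component of a linear group is an irreducible subgroup of finite index. See [We].

We also use the following consequence of the convexity of $V^+$. If, at each point, the values of two continuous maps into $V^+$ lie in a common ball disjoint from $C_H$, then the straight-line homotopy between them stays in $\Omega_H$.

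Let $\Lambda$ be the Zariski identity component of $\Gamma$. Kassel's proof pushes an element $\gamma$ to infinity along $\gamma a^n$. We need to push a whole complex at once, and the obstacle is cancellation between $\gamma$ and $a^n$. We prevent cancellation by inserting a generic element of $\Lambda$.

### 2.1. Generic products

The next lemma is in the spirit of Abels–Margulis–Soifer [AMS], but it needs no assumption on the Zariski closure.

**Lemma 1.** *There are a constant $C_0$ and a finite set $E\subset\Lambda$, containing $1$ and having the same linear span in $\mathrm M_N(\mathbf k)$ as $\Lambda$, with the following property. For all $g,h\in G$ there is $e\in E$ such that*
$$\chi_i(\mu(gfh))\le\chi_i(\mu(geh))+C_0\qquad\text{for all }f\in E\text{ and all }i. \tag{1}$$

*Proof.* Let $\mathcal A_i$ be the linear span of $\tau_i(\Lambda)$, and give $\mathcal A_i^*$ the sup norm in some basis.

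Suppose we are given a nonzero form $\ell_i\in\mathcal A_i^*$ for each $i$. Each $\ell_i\circ\tau_i$ is a regular function that does not vanish identically on $\Lambda$. By irreducibility, some element of $\Lambda$ is a zero of none of them.

The product of the unit spheres of the $\mathcal A_i^*$ is compact. Hence there are a finite $E\subset\Lambda$ and $\varepsilon>0$ such that every tuple $(\ell_i)$ of nonzero forms admits $e\in E$ with
$$|\ell_i(\tau_i(e))|\ge\varepsilon\|\ell_i\|\qquad\text{for all }i.$$
Enlarge $E$ so that it contains $1$ and has the same span as $\Lambda$.

Now fix $g,h$. The matrix entries of $\tau_i(g)M\tau_i(h)$ are linear forms in $M\in\mathcal A_i$. Let $\ell_i$ be one of largest norm, and choose $e$ as above. Some entry of $\tau_i(geh)$ has absolute value at least $\varepsilon\|\ell_i\|$. For $f\in E$, every entry of $\tau_i(gfh)$ has absolute value at most $C'\|\ell_i\|$, where $C'$ is independent of $g,h$. Equivalence of norms and (F3) give (1). ∎

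### 2.2. The main case

Assume that some $a\in\Lambda$ has no nonzero power in the centre of $\Lambda$. In particular, $a$ has infinite order. For $(\gamma,n)\in\Gamma\times\mathbb N$, choose $e=e(\gamma,n)$ by Lemma 1 applied to $(g,h)=(\gamma,a^n)$, and put
$$\nu(\gamma,n)=\mu(\gamma ea^n).$$

By (1), the number $\chi_i(\nu(\gamma,n))$ is within $C_0$ of $\max_{f\in E}\chi_i(\mu(\gamma fa^n))$. By (F1), this maximum changes by a bounded amount when $\gamma$ is multiplied on the left by an element of $S$, or when $n$ changes by one. Hence there is $D\ge\max_{s\in S\cup E}\|\mu(s)\|$ such that
$$\|\nu(\gamma',n')-\nu(\gamma,n)\|\le D\quad\text{if }\gamma'\in(S\cup\{1\})\gamma\text{ and }|n-n'|\le1. \tag{2}$$
Also, by (F1),
$$\|\nu(\gamma,0)-\mu(\gamma)\|\le D,\qquad \|\nu(\gamma,n)-\mu(a^n)\|\le\|\mu(\gamma)\|+D. \tag{3}$$

**Lemma 2.** *The distance $d(\nu(\gamma,n),C_H)$ tends to infinity as $(\gamma,n)$ leaves the finite subsets of $\Gamma\times\mathbb N$.*

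*Proof.* Suppose the distance is bounded on an infinite set $I$. By (F2), the elements $\gamma\, e(\gamma,n)\,a^n$ take finitely many values on $I$. By (1) and the nonnegativity of the $\chi_i$, the vectors $\mu(\gamma fa^n)$ are then bounded on $I$ for every $f\in E$.

Since $\Gamma$ is discrete, the tuples $(\gamma fa^n)_{f\in E}$ take finitely many values on $I$. Thus two distinct pairs $(\gamma,n)$ and $(\gamma',n')$ satisfy
$$\gamma fa^n=\gamma'fa^{n'}\qquad\text{for all }f\in E.$$
Taking $f=1$ gives $\gamma'^{-1}\gamma=a^{n'-n}$, so $n\neq n'$. The remaining equations say that $a^{n'-n}$ commutes with $E$. It therefore commutes with the span of $E$, which contains $\Lambda$. This contradicts the choice of $a$. ∎

By Lemma 2, there is a finite $F$ such that $d(\nu(\gamma,n),C_H)>2D$ for all $\gamma\notin F$ and all $n\geq0$. Put $P=P_S(\Gamma\setminus F)$. Extend each $\nu(\cdot,n)$ affinely over $P$, and interpolate linearly in $n$. This gives a continuous family $\nu_t:P\to V^+$ for $t\ge0$.

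Let $x$ lie in a simplex with vertex $\gamma$. By (2), $\nu_t(x)$ is within $D$ of $\nu(\gamma,\lfloor t\rfloor)$. By (F1) and (3), $\mu(x)$ is within $2D$ of $\nu(\gamma,0)$. Hence $\mu|_P$ and all the $\nu_t$ take values in $\Omega_H$, and $\mu|_P\simeq\nu_0$ there.

Let $\sigma:[0,\infty)\to V^+$ be the piecewise linear path with $\sigma(n)=\mu(a^n)$. By (F1) and (F2), $d(\sigma(t),C_H)\to\infty$. Choose a continuous nondecreasing function $T:[0,\infty)\to[0,\infty)$ such that
$$d(\sigma(t),C_H)>r\qquad\text{whenever }t\ge T(r).$$
Let $r:P\to[0,\infty)$ be the affine extension of $\gamma\mapsto\|\mu(\gamma)\|+D$. By (3),
$$\|\nu_t(x)-\sigma(t)\|\le r(x)\qquad\text{for all }t,x.$$
We obtain homotopies in $\Omega_H$:
$$\nu_0\ \simeq\ \big[x\mapsto\nu_{T(r(x))}(x)\big]\ \simeq\ \big[x\mapsto\sigma(T(r(x)))\big].$$
The first is $(x,s)\mapsto\nu_{sT(r(x))}(x)$, and the second is the straight-line homotopy. The last map factors through $\sigma:[T(0),\infty)\to\Omega_H$, so it is null-homotopic. This proves Theorem A in the main case.

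### 2.3. The remaining case

Now suppose that $\Lambda/Z(\Lambda)$ is a torsion group. It is linear, because it acts faithfully by conjugation on the span of $\Lambda$. By (F4), every finitely generated subgroup of $\Gamma$ is therefore virtually abelian.

It suffices to prove the theorem for a larger $S$. We may thus assume that $S$ contains an element $a$ of infinite order, and that $S$ generates $\Gamma$ if $\Gamma$ is finitely generated.

Put $\Gamma_0=\langle S\rangle$. Choose a finite-index subgroup $A\cong\mathbb Z^n$ of $\Gamma_0$, and a set $R$ of representatives for $\Gamma_0/A$. Define $\zeta:\Gamma_0\to A\subset\mathbb R^n$ by $\gamma\in R\,\zeta(\gamma)$. This map is finite-to-one and sends adjacent vertices to points at uniformly bounded distance. Fix a $\mathbb Z^n$-invariant triangulation of $\mathbb R^n$ with vertex set $\mathbb Z^n$.

The components of $P_S(\Gamma)$ are the complexes $P_S(\Gamma_0g)$. For $g\in\Gamma$, define two maps by affine extension:
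$$\zeta_g:P_S(\Gamma_0g)\to\mathbb R^n,\quad \zeta_g(\gamma g)=\zeta(\gamma),$$
$$\theta_g:\mathbb R^n\to V^+,\quad \theta_g(z)=\mu(zg)\quad(z\in A).$$
By (F1), there is a constant $D$, independent of $g$, with the following properties.

- If $x$ lies in a simplex of $P_S(\Gamma_0g)$ with vertex $v$, then $\mu(x)$ and $\theta_g(\zeta_g(x))$ are within $D$ of $\mu(v)$.
- If $y$ lies in a simplex of $\mathbb R^n$ with vertex $z$, then $\theta_g(y)$ is within $D$ of $\mu(zg)$.

*Suppose $\Gamma$ is finitely generated*, so that $\Gamma=\Gamma_0$. By (F2), $\theta_1$ maps the complement of some closed ball $\mathcal B$ into $\Omega_H$. For large $F$, the map $\zeta_1$ sends $P_S(\Gamma\setminus F)$ into $\mathbb R^n\setminus \mathcal B$, and $\mu\simeq\theta_1\circ\zeta_1$ in $\Omega_H$ on this complex. Since $\mathbb R^n\setminus \mathcal B\simeq\mathbb S^{n-1}$, this proves part (2).

*Suppose $\Gamma$ is not finitely generated*, so that $\Gamma_0$ has infinite index. Call a coset $\Gamma_0g$ *good* if $d(\mu(v),C_H)>D$ for all $v\in\Gamma_0g$. By (F2), all but finitely many cosets are good. For a good coset, $\theta_g(\mathbb R^n)\subset\Omega_H$ and $\mu\simeq\theta_g\circ\zeta_g$ in $\Omega_H$. So $\mu$ is null-homotopic on its Rips complex.

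For any $g,g'$, the points $\mu(a^jg)$ and $\mu(a^jg')$ stay at bounded distance from each other as $j\to\infty$, while their distance to $C_H$ tends to infinity. Hence all good cosets map into the same path component of $\Omega_H$.

For each of the finitely many other cosets $\Gamma_0g$, choose $t\in\Gamma$ with $\Gamma_0gt$ good. Right multiplication by $t$ is a simplicial isomorphism and changes $\mu$ by at most $\|\mu(t)\|$. By (F2), after deleting finitely many vertices of $\Gamma_0g$, the map $\mu$ is homotopic in $\Omega_H$ to the null-homotopic map $x\mapsto\mu(xt)$.

All these null-homotopies end in one path component of $\Omega_H$, so they combine into a null-homotopy on $P_S(\Gamma\setminus F)$. This completes the proof of Theorem A. ∎

When $n=1$, the two points of $\mathbb S^0$ correspond to the large positive and large negative powers of a generator of $A$. The opposition involution interchanges their components. This recovers the virtually cyclic case of Kassel's theorem as well.

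### 2.4. The exception is necessary in every corank

Take $G=\mathrm{SL}_3(\mathbf k)^m$ and $H=\mathrm{SL}_2(\mathbf k)^m$. Let $\lambda:V\to\mathbb R^m$ record the middle coordinate in each factor. Then $C_H=V^+\cap\ker\lambda$.

Let $a=\operatorname{diag}(t^2,t^{-1},t^{-1})$ with $|t|>1$. There is $\kappa>0$ such that the middle coordinate of $\mu(a^j)$ is $-\kappa j$ for every $j\in\mathbb Z$. On $\Gamma=\langle a\rangle^m\cong\mathbb Z^m$ we thus have $\lambda\circ\mu=-\kappa\,\mathrm{id}$, and the action is proper by (F2).

For $S=\{-1,0,1\}^m$, the triangulated boundary of a large cube lies in $P_S(\Gamma\setminus F)$. It maps to $\mathbb R^m\setminus\{0\}$ by a homotopy equivalence. So $\mu$ is not null-homotopic for any $F$.

## 3. A fibration over the symmetric space

From now on, $G$ is a real group as in Theorem B and $H$ is any closed subgroup.

Let $X=G/K$, with base point $o$. The form $B(\xi,\eta)=\operatorname{tr}(\xi\eta)$ on $\mathfrak g$ is $\operatorname{Ad}(G)$-invariant. Each $x\in X$ determines a $B$-orthogonal Cartan decomposition $\mathfrak g=\mathfrak k_x\oplus\mathfrak p_x$, with $B$ negative definite on $\mathfrak k_x$ and positive definite on $\mathfrak p_x\cong T_xX$. This makes $X$ a Hadamard manifold. We use the norm given by $B$ on the target of $\mu$.

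Write $\xi_X$ for the vector field on $X$ induced by $\xi\in\mathfrak g$. If $\xi=\xi'+\xi''\in\mathfrak k_x\oplus\mathfrak p_x$, then
$$|\xi_X(x)|^2=B(\xi'',\xi'')\ge B(\xi,\xi). \tag{4}$$
Consequently, **for any two points $x,z\in X$, the evaluation map $\mathfrak p_z\to T_xX$ is an isomorphism whose inverse has norm at most one.** This uniform bound replaces the use of Anosov representations.

Let a discrete group $\Gamma$ act smoothly, properly and cocompactly on a connected manifold $Y$. Let $\delta:Y\to G/H$ be a local diffeomorphism, equivariant for $\rho:\Gamma\to G$. Fix a $\Gamma$-invariant Riemannian metric on $Y$. It is complete by cocompactness.

Choose a smooth $\rho$-equivariant map $b:Y\to X$. Such maps exist: take a nonnegative $\psi\in C_c^\infty(Y)$ with
$$\sum_{\gamma\in\Gamma}\psi(\gamma^{-1}y)=1, \tag{5}$$
and let $b(y)$ be the Riemannian centre of mass of the points $\rho(\gamma)o$ with weights $\psi(\gamma^{-1}y)$.

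For $\xi\in\mathfrak g$, let $\xi_Y$ be the pullback under $\delta$ of the vector field induced by $\xi$ on $G/H$. An element $\gamma\in\Gamma$ carries $\xi_Y$ to $(\operatorname{Ad}\rho(\gamma)\xi)_Y$. Moreover, $\operatorname{Ad}\rho(\gamma)$ maps $\mathfrak p_{b(y)}$ isometrically onto $\mathfrak p_{b(\gamma y)}$. By cocompactness, there is therefore $L>0$ with
$$|\xi_Y(y)|\le L\sqrt{B(\xi,\xi)}\qquad(y\in Y,\ \xi\in\mathfrak p_{b(y)}). \tag{6}$$

Define
$$Q=\{(y,g)\in Y\times G:\delta(y)=gH\},\qquad \pi:Q\to X,\quad\pi(y,g)=go .$$
The manifold $Q$ is closed in $Y\times G$ and is a principal $H$-bundle over $Y$. Its projection to $G$ is a local diffeomorphism. Thus $\pi$ is a submersion, and $Q_o=\pi^{-1}(o)$ is a manifold of dimension $\dim K$.

**Proposition 3.**

1. *Every smooth path $x:[0,1]\to X$ of length $\ell$ lifts to $Q$, from any point above $x(0)$, to a path whose $Y$-component has length at most $L\ell$.*
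2. *There is a diffeomorphism $Q\cong X\times Q_o$ that identifies $\pi$ with the first projection and commutes with the right action of $K\cap H$.*
3. *If $Q_o$ is compact, then the projection $Q\to G$ and the map $\delta$ are finite coverings.*

*Proof.* We construct a complete Ehresmann connection for $\pi$. Let $(y,g)\in Q$ and $v\in T_{go}X$. By (4), there is a unique $\xi\in\mathfrak p_{b(y)}$ with $\xi_X(go)=v$, and it satisfies $B(\xi,\xi)\le|v|^2$. Define the horizontal lift of $v$ to be
$$\big(\xi_Y(y),\ \xi g\big).$$
This vector is tangent to $Q$ and projects to $v$. It depends smoothly on $(y,g,v)$ and linearly on $v$. The construction is invariant under the right action of $K\cap H$.

Let $(y_t,g_t)$ be a horizontal lift of $x(t)$ defined on $[0,t_0)$, with $t_0\leq 1$. Let $\xi_t\in\mathfrak p_{b(y_t)}$ be the corresponding elements. By (6),
$$|\dot y_t|\le L|\dot x(t)| .$$
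Since $Y$ is complete, $y_t$ stays in a compact set. Then $b(y_t)$ also stays in a compact set. As $B(\xi_t,\xi_t)\le|\dot x(t)|^2$, the elements $\xi_t$ are bounded in $\mathfrak g$.

Now $\dot g_t=\xi_tg_t$, and right-invariant Riemannian metrics on $G$ are complete. So $g_t$ stays in a compact set too. The lift therefore stays in a compact subset of $Q$ and can be continued. This proves (1).

For (2), send $(x,q)\in X\times Q_o$ to the endpoint of the horizontal lift, starting at $q$, of the geodesic from $o$ to $x$. Lifting the reversed geodesic gives the inverse map. Both maps are smooth, by smooth dependence of solutions of differential equations on parameters.

If $Q_o$ is compact, then $\pi$ is proper by (2), and so $Q\to G$ is proper. For a compact $\mathcal C\subset G$, the set $\delta^{-1}(\mathcal CH/H)$ is the projection to $Y$ of the compact set $Q\cap(Y\times \mathcal C)$. Hence $\delta$ is proper as well. A proper local diffeomorphism into a connected manifold is a finite covering, which proves (3). ∎

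## 4. Proof of Theorem C

Put $\Sigma=\delta^{-1}(KH/H)$. It is a $d$-manifold without boundary, and $Q_o$ is a principal $K_H$-bundle over it.

The space $H/K_H$ is contractible, so the fibre bundle $Q/K_H\to Y$ is a homotopy equivalence. By Proposition 3(2),
$$Y\simeq Q/K_H\cong X\times\Sigma\simeq\Sigma .$$
In particular, $\Sigma$ is connected.

A connected $d$-manifold without boundary has nonzero $H_d(\,\cdot\,;\mathbb Z/2)$ exactly when it is compact. If $\Sigma$ is compact, then so is $Q_o$, and $\delta$ is a finite covering by Proposition 3(3). Conversely, if $\delta$ is a finite covering, then $\Sigma$ is compact. ∎

## 5. Proof of Theorem B

Let $Y=G/H$ with the given action of $\Gamma$. Fix a $\Gamma$-invariant Riemannian metric on $Y$ and a function $\psi$ as in (5). Put $Z=KH/H$. Choose a relatively compact open set $U\supset Z$ with $\Gamma U=Y$.

Throughout, $\rho$ lies in a neighbourhood of the inclusion, which we shrink finitely many times.

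### Step 1. An equivariant local diffeomorphism

This step is a form of the Ehresmann–Thurston principle. We construct a smooth map $u=u_\rho:Y\to G$ such that
$$u(\gamma y)=\rho(\gamma)\,u(y)\,\gamma^{-1}, \tag{7}$$
and such that $u\to1$ in the uniform $C^1$ topology on $U$ as $\rho$ tends to the inclusion.

Put $z_\gamma=\rho(\gamma)\gamma^{-1}$. For $y\in U$, consider the following equation in $z\in G$:
$$\sum_\gamma\psi(\gamma^{-1}y)\,\log(z^{-1}z_\gamma)=0. \tag{8}$$
Only a fixed finite set of $\gamma$ contributes. When all these $z_\gamma$ equal $1$, the point $z=1$ is a solution, and the derivative in $z$ there is $-\mathrm{id}$.

Apply the implicit function theorem, uniformly over the compact simplex of weights. It gives a neighbourhood $O$ of $1$ such that, for $\rho$ close to the inclusion, (8) has a unique solution $u(y)\in O$. This solution is smooth in the weights and the $z_\gamma$, which gives the required $C^1$ convergence.

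Suppose that $y$ and $\beta y$ both lie in $U$. Only finitely many $\beta\in\Gamma$ can occur. Since $z_{\beta\gamma}=\rho(\beta)z_\gamma\beta^{-1}$, the element $z'=\rho(\beta)u(y)\beta^{-1}$ satisfies
$$z'^{-1}z_{\beta\gamma}=\beta\big(u(y)^{-1}z_\gamma\big)\beta^{-1}.$$
For $\rho$ close to the inclusion, $z'$ thus lies in $O$ and solves (8) at $\beta y$. By uniqueness, $z'=u(\beta y)$. Hence (7) extends $u$ consistently from $U$ to $Y$.

Set $\delta(y)=u(y)\cdot y$. By (7), $\delta$ is $\rho$-equivariant. It is $C^1$-close to the identity on $U$. So it is a local diffeomorphism on $U$, hence on all of $Y$, and we may also assume that
$$\delta(U)\supset Z. \tag{9}$$

### Step 2. The map $\delta$ is a diffeomorphism

Form $Q$ as in §3. The map
$$G\to Q,\qquad g\mapsto\big(gH,\ u(gH)g\big)$$
is a diffeomorphism, with inverse $(y,g)\mapsto u(y)^{-1}g$. By Proposition 3(2),
$$Q_o\simeq Q\cong G\simeq K .$$
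Thus $Q_o$ is a connected manifold of dimension $\dim K$ with nonzero mod 2 homology in that degree. It is therefore compact.

By Proposition 3(3), the map
$$\Phi:G\to G,\qquad\Phi(g)=u(gH)g$$
is a covering. Its restriction to $K$ is uniformly close to the inclusion $K\hookrightarrow G$, hence homotopic to it. So $\Phi$ is surjective on fundamental groups, and is a diffeomorphism. It commutes with right multiplication by $H$ and induces $\delta$ on $G/H$. Hence $\delta$ is a diffeomorphism.

The action via $\rho$ is therefore smoothly conjugate to the original action. In particular, it is proper and cocompact, and $\rho(\Gamma)$ is discrete.

The kernel of $\rho$ is contained in the finite kernel of the original action on $Y$. Near the inclusion, $\rho$ kills no nontrivial element of that finite group. So $\rho$ is faithful. This proves (1).

### Step 3. The uniform estimate

Fix a smooth map $b_0:Y\to X$ that is equivariant for the inclusion. In §3 take $b(y)=u(y)b_0(y)$, which is $\rho$-equivariant by (7). On $U$, the maps $b$ and $\delta$ take values in fixed compact sets, and $(d\delta)^{-1}$ is uniformly bounded. So (6) holds with a single constant $L$ for all $\rho$ near the inclusion.

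Let $\gamma\in\Gamma$ and $h\in H$. Put $v=\mu(\rho(\gamma))$ and $w=\mu(h)$, and write
$$\rho(\gamma)=k_1\exp(v)k_2,\qquad h=k_3\exp(w)k_4,\qquad k_i\in K.$$
The element $g=k_1k_3^{-1}h$ satisfies
$$gH\in Z,\qquad d_X(go,\rho(\gamma)o)=\|v-w\| .$$
By (9), the point $y=\delta^{-1}(gH)$ lies in $U$.

Use Proposition 3(1) to lift the geodesic from $go$ to $\rho(\gamma)o$, starting at $(y,g)$. The endpoint $(y',g')$ satisfies
$$d_Y(y,y')\le L\|v-w\|,\qquad g'\in\rho(\gamma)K .$$
Then $\delta(\gamma^{-1}y')=\rho(\gamma)^{-1}g'H\in Z$. By (9) and the injectivity of $\delta$, we get $y'\in\gamma U$.

Fix $y_0\in U$. Taking the infimum over $h\in H$ gives
$$d_Y(y_0,\gamma y_0)\le L\,d\big(\mu(\rho(\gamma)),\mu(H)\big)+2\operatorname{diam}U .$$
By the Švarc–Milnor lemma, $\Gamma$ is finitely generated and the left side is at least $c_1|\gamma|-C_1$ for some $c_1,C_1>0$. These constants depend only on the original action and the metric on $Y$. This proves (2). ∎
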